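\documentclass[letterpaper,11pt]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Fthree{\mathbb F_3}
\def\K{\mathcal K}
\def\eps{\varepsilon}
\def\trace{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\rank{\operatorname{rank}}
\def\Id{\operatorname{Id}}

\title{The Matrix Entropy Lower Bound for Fourier Transform Computation is Essentially Tight in the Well Conditioned Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
How much numerical stability must be given up in order to beat the FFT? Using matrix entropy, Ailon proved that an in-place Fourier algorithm needs $\Omega(n\log n)$ gates if the gates are unitary, and $\Omega(\kappa^{-1}n\log n)$ gates if all its intermediate transformations have condition number at most $\kappa$. He conjectured that the dependence on $\kappa$ should be logarithmic. Recent algorithms with $o(n\log n)$ operations are stated for unrestricted exact arithmetic, and do not determine this tradeoff.
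In this work we show that for every $\eps>0$ and every $1\le\kappa\le\sqrt{\log n}$, the normalized Fourier and Walsh-Hadamard transforms of order $n=2^k$ can be computed exactly, in place and with condition number at most $\kappa$, using $O(\kappa^{-1+\eps}n\log n)$ gates. This disproves the conjecture and determines the tradeoff up to a factor $\kappa^{\eps}$. It also follows that the normalized Fourier transform of any order takes $n(\log n)^{1/2+o(1)}$ steps or fewer in Morgenstern's bounded coefficient model. Matrix entropy therefore gives the correct exponent for the price of speed: a speedup by a factor $b$ requires condition number $b^{1+o(1)}$, and no more.
\end{abstract}

\section{Introduction}

The Fast Fourier Transform \cite{CT} evaluates the Fourier transform of order $n$ by a linear algorithm with $O(n\log n)$ steps, each forming a linear combination of two earlier values. Morgenstern \cite{Mor} showed, by following a determinant, that $\frac12 n\log_2n$ steps are needed for the \emph{unnormalized} transform when the coefficients have modulus at most $1$. His argument says nothing about the \emph{normalized} transform, which is unitary. Ailon \cite{A13} replaced the determinant by the entropy of the squared moduli of the matrix entries, and obtained the same bound for the normalized transform in circuits of $2\times2$ unitary gates.

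Ailon then allowed gates that rescale a coordinate \cite{A16}. If every prefix of the computation has condition number at most $\kappa$, an extension of the entropy argument gives a lower bound of $\Omega(\kappa^{-1}n\log n)$. He asked whether this tradeoff is tight, and interpreted it in terms of overflow and underflow in \cite{A15}. In later work he conjectured that it is exponentially far from the truth, so that a speedup by a factor $b$ should require condition number $\exp(\Omega(b))$; see \cite{Apara} and \cite[Section 1.2]{AY}.

In 2026, preprints of OpenAI showed that the FFT is not optimal when coefficients are unrestricted \cite{O1,O2}; see \cite{YL} for a numerical refinement. A further preprint \cite{O3}, which we know through the account in \cite{Tom}, gives an upper bound of $n(\log n)^{1/2+o(1)}$ and a lower bound of $\Omega(n\sqrt{\log n})$ in that model. We are not aware of conditioning bounds for these algorithms. Iterating a fixed saving on unitary subproblems can be expected to give a condition number that is \emph{some} power of the speedup, with an exponent depending on the construction. Which exponent is really necessary?

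In this work we show that the exponent is $1$. The entropy bound is tight, up to a factor $\kappa^\eps$, from the unitary case $\kappa=1$ all the way to $\kappa=\sqrt{\log n}$. By the lower bound of \cite{O3}, a larger condition number can then gain at most a factor $(\log n)^{o(1)}$. Our proofs use none of the 2026 results.

The main idea is to reduce a transform on $mf$ digits to about $\sqrt m$ transforms on $f$ digits, with condition number about $\sqrt m$. At each frequency, the task is to multiply $m$ unknown cube roots of unity. We build a cheaply applicable Hermitian matrix whose eigenvalues are integers, each of which determines the product. Almost all of them have magnitude at most about $\sqrt m$, so a polynomial of about that degree gives the right answer on most of the space. On the rest of the space, however, this polynomial can be exponentially large. We overcome this in two steps. First, feedback through a small number of coordinates restrains the growth, and the error caused by the feedback is cancelled exactly. Second, random rotations between the levels of the recursion prevent the remaining bad directions from lining up.

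Interpolation on typical Hamming weights is due to Alman and Williams \cite{AW}. The set system we use is in the style of Frankl and Wilson \cite{FW}, and computing in registers that already hold data follows \cite{BC,BCKLS}. Recursion on a finite saving is the approach of \cite{O1,O2}. We claim no novelty for the operation count $n(\log n)^{1/2+o(1)}$ by itself, and Section~\ref{sec:count} may well overlap with the construction in \cite{O3}. The contribution here is the control of the condition number.

\section{The Well Conditioned Layered Circuit}

A layered circuit is a sequence of vectors $L_0,\dots,L_N\in\C^n$, starting with the input and ending with the output. Each is obtained from its predecessor by one gate. A gate either applies a $2\times2$ unitary matrix to two coordinates, or multiplies one coordinate by a constant of modulus between $1/2$ and $2$. Write $L_t=M_tL_0$, and let $\|\cdot\|$ be the spectral norm. The circuit is \emph{$\kappa$-well conditioned} if $\|M_t\|\,\|M_t^{-1}\|\le\kappa$ for all $t$. Its \emph{stretch} is the maximum of $\|M_t\|$ and $\|M_t^{-1}\|$ over all $t$.

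A circuit of stretch $\sqrt\kappa$ is $\kappa$-well conditioned. If it computes a unitary matrix, its state never has norm above $\sqrt\kappa\,\|L_0\|$, and an error introduced at any step is amplified by at most $\sqrt\kappa$. Without the scaling gates we recover the model of \cite{A13}. The model of \cite{A16} is real and allows arbitrary nonzero scalings. Separating real and imaginary parts turns our circuits into circuits of that model, with $O(1)$ times as many gates and at most twice the condition number.

Let $F_n(j,l)=n^{-1/2}e^{-2\pi i jl/n}$. Let $H$ be the normalized $2\times2$ Hadamard matrix, and $H_n=H^{\otimes k}$ for $n=2^k$. Logarithms are to base $2$.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a constant $C$ such that the following holds. For every power of two $n\ge2$ and every $\kappa\ge1$, each of $F_n$ and $H_n$ is computed by a layered circuit on $n$ coordinates, of stretch at most $\sqrt\kappa$, with at most
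$$ C\left(\frac{n\log n}{\kappa^{1-\eps}}+n(\log n)^{1/2+\eps}\right) $$
gates. For arbitrary $n\geq 2$ the same bounds hold for a circuit on fewer than $12n$ coordinates that computes a unitary matrix of the form $F_n\oplus V'$.
\end{thm}

\begin{cor}
Let $0<\eps<1$, let $n$ be a power of two, and let $1\le\kappa\le\sqrt{\log n}$. The least number of gates in a $\kappa$-well conditioned circuit for $F_n$ or $H_n$ is $\Omega(\kappa^{-1}n\log n)$ and $O_\eps(\kappa^{-1+\eps}n\log n)$.
\end{cor}
\begin{proof}
The lower bound is the main theorem of \cite{A16}, applied to the real form of the circuit. (The real form of $H_n$ is $\Id_2\otimes H_n$, which is $O(n)$ gates away from $H_{2n}$.) For the upper bound use Theorem~\ref{thm:main} with $\eps/2$, and note that $(\log n)^{1/2+\eps/2}\le\kappa^{-1+\eps}\log n$.
\end{proof}

\begin{cor}
For every $\eps>0$ and $n\ge2$, the matrix $F_n$ is computed by a linear algorithm with $O_\eps(n(\log n)^{1/2+\eps})$ steps and coefficients of modulus at most $1$.
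\end{cor}
\begin{proof}
Take $\kappa=\sqrt{\log n}$ and set the extra inputs to $0$. A unitary gate is two such steps, and a scaling $x\mapsto cx$ is the step $\frac c2x+\frac c2x$.
\end{proof}

The theorem is an existence statement, and the constant $C$ is far too large for practical use. The proof occupies the rest of the paper. Sections~\ref{sec:schemes} and~\ref{sec:base} construct one finite object, depending only on $\eps$. Section~\ref{sec:circuits} applies it recursively.

\section{Query Schemes}\label{sec:schemes}

Let $\omega=e^{2\pi i/3}$, and let $B$ range over the symmetric $m\times m$ matrices over $\Fthree$. A \emph{scheme} of order $m$ and width $w$ is a sequence of invertible $w\times w$ matrices, called steps, of two kinds.
\begin{enumerate}
\item A \emph{constant} step does not depend on $B$. It costs nothing.
\item A \emph{query} is given by $I\subseteq[w]$ and $u\in\Fthree^m$. It multiplies the coordinates in $I$ by $\omega^{u^TBu}$, and costs $|I|/w$.
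\end{enumerate}
Let $M_t(B)$ be the product of the first $t$ steps. The scheme is \emph{correct} if the product of all steps is $\omega^{\trace B}\Id$ for every $B$. Its \emph{cost} is the total cost of its steps, and its \emph{stretch} is the maximum of $\|M_t(B)^{\pm1}\|$ over $t$ and $B$. Querying the $m$ unit vectors gives cost $m$ and stretch $1$.

\begin{thm}\label{thm:scheme}
For every $\delta>0$ there is a correct scheme of some order $m\ge4$, with cost at most $m^{1/2+\delta}$ and stretch at most $m^{1/4+\delta}$.
\end{thm}

We first prove a weaker statement, with more kinds of steps and an average notion of stretch. An \emph{extended scheme} may also use the following.
\begin{enumerate}
\item[3.] A \emph{parallel query} multiplies each coordinate $j\in I$ by $\omega^{u_j^TBu_j}$, with a separate vector $u_j$ for each $j$. It costs $|I|/w$.
\item[4.] A \emph{look-up} applies to the coordinates in $I$ an invertible matrix $Z(\diag B)$, which depends arbitrarily on the diagonal of $B$. It costs $m|I|/w$.
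\end{enumerate}
Write $\|\cdot\|_F$ for the Frobenius norm. An extended scheme has \emph{mean stretch} at most $a$ if two conditions hold for all $B$. First, $\|M_t^{\pm1}\|_F\le a\sqrt w$ for all $t$. Second, if $M$ is the partial product just before or just after a non-constant step on a set $I$, then
\begin{equation}\label{eq:mean}
\|M(I,:)\|_F\le a\sqrt{|I|}\ ,\qquad \|M^{-1}(:,I)\|_F\le a\sqrt{|I|}\ .
\end{equation}

\begin{prop}\label{prop:base}
For every $\delta>0$ there are correct extended schemes of arbitrarily large order $m$, with cost at most $m^{1/2+\delta}$ and mean stretch at most $m^{1/4+\delta}$.
\end{prop}

The proof is in Section~\ref{sec:base}. We now deduce Theorem~\ref{thm:scheme}, using two lemmas. We will use that every quadratic form $Q$ over $\Fthree$ satisfies
\begin{equation}\label{eq:line}
Q(z)+Q(z+u)+Q(z+2u)=-Q(u)\ .
\end{equation}

\begin{lem}\label{lem:basic}
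A correct extended scheme of cost $c$ and mean stretch at most $a$ can be converted to a correct scheme of the same order, with cost at most $24c$ and mean stretch at most $a$.
\end{lem}
\begin{proof}
To remove look-ups, take one copy of the coordinates for each $\sigma\in\Fthree^m$, and let copy $\sigma$ run the scheme on $B+\diag\sigma$. A parallel query becomes a parallel query followed by constant phases. To perform a look-up on $I$, apply the translation $\sigma\mapsto\sigma+\diag B$ to the coordinates $I\times\Fthree^m$, apply the constant matrix $Z(\sigma)$ in copy $\sigma$, and translate back. In the Fourier basis of $\Fthree^m$, a translation multiplies by phases $\omega^{\sum_i\tau_iB_{ii}}$ with $\tau_i\in\{0,1,2\}$. It therefore takes $2m$ parallel queries, each using only a unit vector and the zero vector. At the end, multiply copy $\sigma$ by $\omega^{-\sum_i\sigma_i}$.

While a step on $I$ is being simulated, the partial product is $\bigoplus_\sigma M(B+\diag\sigma)$, with $M$ taken before or after that step, followed by a unitary matrix on $I\times\Fthree^m$. Hence the bound on the mean stretch is preserved. The cost grows by a factor of at most $4$.

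To remove parallel queries, take one copy of the coordinates for each $z\in\Fthree^m$, and let the constant steps act on each copy. Replace a parallel query on $I$ as follows. For every $t\in\Fthree$ and $y\in\Fthree^m$, query $y$ twice on the set $I_{t,y}=\{(j,y-tu_j):j\in I\}$. By \eqref{eq:line}, coordinate $(j,z)$ is multiplied in total by $\omega^{u_j^TBu_j}$. During these queries the partial product is $M\otimes\Id$ followed by a diagonal unitary matrix. Each $I_{t,y}$ contains exactly one copy of each $j\in I$, so \eqref{eq:mean} is preserved. The cost grows by a factor of $6$.
\end{proof}

\begin{lem}\label{lem:compose}
There is an absolute constant $C_1$ with the following property. If there is a correct scheme of order $m$, cost $c$, stretch $\Lambda$ and mean stretch at most $a$, then for every $\ell\ge1$ there is a correct scheme of order $m^\ell$, cost $c^\ell$ and stretch at most $\Lambda(C_1a)^\ell$.
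\end{lem}
\begin{proof}
Let $V$ be a Haar distributed unitary matrix of order $p$, and let $Y,X$ be fixed matrices for which $YVX$ is defined. Put $|X|=\|X\|_F/\sqrt p$. Then
\begin{equation}\label{eq:chevet}
\mathbb E\|YVX\|=O\big(\|Y\|\,|X|+|Y|\,\|X\|\big)\ ,\qquad \mathbb E|YVX|^2=|Y|^2|X|^2\ .
\end{equation}
The equality is a direct computation. For the inequality, let $G$ be a standard complex Gaussian matrix. Chevet's inequality \cite[Section 8.7]{Ver} gives $\mathbb E\|YGX\|=O(\|Y\|\|X\|_F+\|Y\|_F\|X\|)$. In the polar decomposition $G=VS$ the factors are independent, $V$ is Haar distributed, and $\mathbb ES=s\Id$ with $s=\Omega(\sqrt p)$. Jensen's inequality now gives \eqref{eq:chevet}; this comparison is from \cite{MP}. Both $\|YVX\|$ and $|YVX|$ are $\|Y\|\|X\|$-Lipschitz functions of $V$ in the Frobenius metric. By concentration on the unitary group \cite[Chapter 5]{Mec}, each exceeds its mean by $1$ with probability tending to $0$ as $p\to\infty$, provided $\|Y\|\|X\|$ stays bounded.

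We use induction on $\ell$, adding the claim that all partial products and their inverses have Frobenius norm at most $(3a)^\ell$ times the square root of the width. Call the given scheme \emph{outer}, and let $w$ be its width. Call the scheme already built for $\ell$ \emph{inner}. Let its order be $m'$, its width $w'$ and its stretch $\Lambda'$, and put $\rho'=(3a)^\ell$.

For $B$ indexed by $[m]\times[m']$, define
$$ \bar B_{ij}=\sum_l B_{(i,l),(j,l)}\ ,\qquad B^u_{ll'}=\sum_{i,j}u_iu_jB_{(i,l),(j,l')}\ . $$
Then $\trace\bar B=\trace B$ and $\trace B^u=u^T\bar Bu$. A query $u'$ to $B^u$ is the query $u\otimes u'$ to $B$. Run $w'k$ copies of the outer scheme on $\bar B$, where $k$ is large. An outer query $(I,u)$ multiplies $p=|I|w'k$ coordinates by the scalar $\omega^{\trace B^u}$. Implement it on these coordinates by a constant unitary matrix $V$, then $|I|k$ copies of the inner scheme on $B^u$, and then $V^{-1}$. The result is a correct scheme of order $mm'$, and the costs multiply.

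During an inner call, the affected rows of the partial product are $YVX$, where $Y$ is a multiple copy of an inner partial product and $X=M(I,:)\otimes\Id$. We have $\|Y\|\le\Lambda'$, $|Y|\le\rho'$, $\|X\|\le\Lambda$, and $|X|\le a$ by \eqref{eq:mean}. The other rows are rows of $M\otimes\Id$. The adjoint of the inverse has the same form and satisfies the same bounds. The number of choices of $B$ and of the time step does not depend on $k$. For large $k$ we can therefore choose the matrices $V$ so that all these quantities exceed their means by at most $1$.

Since $a,\rho'\ge1$, the new normalized Frobenius norms are at most $(a\rho'+1)+a\le3a\rho'$. The new stretch is $O(a\Lambda'+\Lambda\rho')$. For a large enough $C_1$, this is at most $\Lambda(C_1a)^{\ell+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Apply Proposition~\ref{prop:base} with $\delta/2$, taking $m\ge4$ so large that $m^{\delta/2}\ge\max(24,2C_1)$. Apply Lemma~\ref{lem:basic}, and let $\Lambda$ be the stretch of the resulting scheme. Then apply Lemma~\ref{lem:compose} with $2^\ell\ge\Lambda$.
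\end{proof}

\section{A Scheme of Small Mean Stretch}\label{sec:base}

We now prove Proposition~\ref{prop:base}. Fix a power of three $q\geq 3$, and let $m=b^{q^2-1}$ with $b\to\infty$. Identify $[m]$ with the strings of length $q^2-1$ over $[b]$. Let $S_1,\dots,S_h\subseteq[m]$ be the sets obtained by fixing the letters in fewer than $q$ positions, including the set $[m]$ itself. Then $h\le2^{q^2}m^{1/(q+1)}$. Put
$$ K=3^{mh}\ ,\quad K_0=\lceil K/m^2\rceil\ ,\quad d=\lceil\sqrt m\log^2m\rceil\ ,\quad \mu=2^{-\log^3m}\ . $$
In this section, implied constants may depend on $q$, except that those in exponents are absolute. All estimates are uniform in $B$. We write $\tilde O(x)$ for $O(x(h\log m)^{O(1)})$. It suffices to achieve cost $\tilde O(\sqrt m)$ and mean stretch $\tilde O(m^{1/4})$, because $q$ may be taken large.

\subsection{Tame Matrices and Shears}

The scheme has six \emph{registers} of $K$ coordinates each. None of them is assumed to hold zero.

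Call a matrix \emph{$a$-tame} if it has norm $m^{O(\log m)}$, and it differs from a matrix of norm $\tilde O(a)$ by a matrix of rank at most $m^{O(1)}\mu K$. \emph{Tame} means $1$-tame. A sum of $O(h)$ tame matrices is tame. A product of one $a$-tame matrix and boundedly many tame matrices is $a$-tame.

A sequence of extended steps has \emph{level $a\geq 1$} if its partial products and their inverses are $a$-tame, and each non-constant step acts on at least $K_0$ coordinates. Such a sequence has mean stretch $\tilde O(a)$. Indeed, the low rank part of an $a$-tame matrix has Frobenius norm at most $m^{O(\log m)}\sqrt{\mu K}=o(\sqrt{K_0})$.

We will repeatedly use the following rule. A concatenation of sequences of level $a$ has level $a$, provided that at each junction the product so far and its inverse are tame. The rule will be nested only a bounded number of times.

A sequence \emph{adds $X$} if its product is the shear $y\leftarrow y+Xx$ between two registers, all other registers being restored. By relabeling, any two registers can serve as $x$ and $y$. A tame constant matrix can be added for free at level $1$.

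\begin{lem}\label{lem:shear}
Suppose $X$ and $Y$ are tame and can be added at level $a$ with cost $c$. Then $-X$, $X^*$ and $XY$ can be added at level $a$ with cost $O(c)$. A sum of $O(h)$ such matrices can be added at level $a$ with the sum of their costs.
\end{lem}
\begin{proof}
For $-X$, negate $y$ before and after. Replacing each step by its inverse adjoint preserves cost and level, and gives $x\leftarrow x-X^*y$. For $XY$, use a third register $v$ and perform $y\leftarrow y-Xv$, $v\leftarrow v+Yx$, $y\leftarrow y+Xv$, $v\leftarrow v-Yx$. Sums are obtained by concatenation.
\end{proof}

Let $U_j$ be the Chebyshev polynomials given by $U_{-1}=0$, $U_0=1$ and $U_{j+1}=2xU_j-U_{j-1}$. Since $U_j(\cos\theta)=\sin((j+1)\theta)/\sin\theta$, we have $|U_j|\le2$ on $[-\frac12,\frac12]$. The recurrence gives $|U_j(x)|\ge3^j$ for real $|x|\ge2$.

\begin{lem}\label{lem:cheb}
Suppose $X$ can be added at level $a$ with cost $c$, and let $Z_0,\dots,Z_{J-1}$ be constant matrices. Suppose that the following are tame: all $Z_j$, all $U_j(X)$ with $j\le J$, and all partial sums of $\sum_jZ_jU_j(X)$ and of $\sum_jZ_jU_{j-1}(X)$. Then $\sum_{j<J}Z_jU_j(X)$ can be added at level $a$ with cost $O(Jc)$.
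\end{lem}
\begin{proof}
Let $v$ be a third register. The map $(x,v)\mapsto(2Xx-v,x)$ and its inverse each take two additions of $\pm X$ and some constant steps. After $j$ applications of this map, the first register holds $U_j(X)x-U_{j-1}(X)v$. For $j=0,\dots,J-1$, add $\frac12Z_j$ times the first register to $y$ and then apply the map. Afterwards undo the $J$ applications. This adds $\frac12\sum_jZ_j(U_j(X)x-U_{j-1}(X)v)$ to $y$. Repeat with $v$ negated, and restore its sign. At each junction, the product so far and its inverse are products of boundedly many block matrices with tame blocks.
\end{proof}

\subsection{The Counting Matrix}\label{sec:count}

\begin{lem}\label{lem:A}
There is a Hermitian matrix $A$ of order $K$, depending only on $\diag B$, such that:
\begin{enumerate}
\item Every eigenvalue of $A$ is an integer congruent to $\trace B$ modulo $3$, and $\|A\|\le2m$.
\item At most $\mu K$ eigenvalues exceed $d$ in absolute value.
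\item $A/(2d)$ and $A/(10d)$ can be added at level $m^{1/4}$ with cost $O(h^2)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $r=r(i,j)\le q^2-1$ be the Hamming distance between strings $i$ and $j$. For $s<q$, the number $\binom{q^2-1-r}{s}$ counts the sets $S_\nu$ that fix $s$ positions and contain both $i$ and $j$. Hence a polynomial in $r$ of degree less than $q$ is a linear combination of the indicators $[i,j\in S_\nu]$. The coefficients are $O(1)$, and they are integers if the polynomial is integer valued. Apply this to $\binom{r+q-1}{q-1}$ and to $\prod_{l=1}^{q-1}(1-\frac r{lq})$. By Lucas' theorem we obtain $e_\nu\in\Fthree$ and real $c_\nu=O(1)$ with
\begin{equation}\label{eq:sets}
\sum_{\nu:\,i,j\in S_\nu}e_\nu=\begin{cases}1&q\mid r\\0&q\nmid r\end{cases}\ ,\qquad
\sum_{\nu:\,i,j\in S_\nu}c_\nu=\begin{cases}1&r=0\\0&r>0,\ q\mid r\end{cases}\ .
\end{equation}

Index a register by the matrices $z\in\Fthree^{m\times h}$, with columns $z_\nu$. Let $Q(z)=\sum_\nu e_\nu z_\nu^TBz_\nu$, and let $D$ be the diagonal matrix with entries $\omega^{Q(z)}$. Each of $D^{\pm1}$ takes at most $2h$ parallel queries. Let $s_i\in\Fthree^{m\times h}$ have $i$'th row $([i\in S_\nu])_\nu$ and all other rows zero. Let $T_i$ be the permutation matrix taking basis vector $z$ to basis vector $z+s_i$. By \eqref{eq:sets}, $Q(s_i)=B_{ii}$, and $s_i,s_j$ are orthogonal with respect to $Q$ when $q\nmid r(i,j)$.

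Both $D^{-1}T_iD^{-1}T_jD^{-1}$ and $DT_jDT_iD$ take basis vector $z$ to a multiple of basis vector $z+s_i+s_j$. The two exponents of $\omega$ are
$$ -Q(z)-Q(z+s_j)-Q(z+s_i+s_j)\quad\mbox{and}\quad Q(z)+Q(z+s_i)+Q(z+s_i+s_j)\ . $$
Their difference modulo $3$ is $Q(z)-Q(z+s_i)-Q(z+s_j)+Q(z+s_i+s_j)$, which vanishes when $q\nmid r(i,j)$. When $i=j$ they equal $B_{ii}$ and $-B_{ii}$, by \eqref{eq:line}. Put $\Gamma_\nu=\sum_{i\in S_\nu}T_i$, and let $\beta_i\in\{-1,0,1\}$ represent $B_{ii}$. By \eqref{eq:sets}, all terms with $i\ne j$ drop out of the following sum:
\begin{equation}\label{eq:X}
X=\sum_\nu c_\nu\left(D^{-1}\Gamma_\nu D^{-1}\Gamma_\nu D^{-1}-D\Gamma_\nu D\Gamma_\nu D\right)=(\omega-\bar\omega)\sum_i\beta_iT_i^{-1}\ .
\end{equation}
Define
$$ A=-\sum_i\beta_i(T_i+T_i^{-1})=\frac{X^*-X}{\omega-\bar\omega}\ . $$

The vectors $s_i$ are linearly independent. So, on a uniformly random character of $\Fthree^{m\times h}$, the eigenvalues of the $T_i$ are independent uniform cube roots of unity. The eigenvalue of $-(T_i+T_i^{-1})$ is then uniform on the list $(-2,1,1)$. It has mean zero and is congruent to $1$ modulo $3$. This proves the first claim, and Hoeffding's inequality proves the second. Hoeffding's inequality also shows that each $\Gamma_\nu/\sqrt m$ is tame.

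We can add $D^{\pm1}$ by applying it to $x$, adding $x$ to $y$, and undoing it. By \eqref{eq:X} and Lemma~\ref{lem:shear}, we can therefore add $\gamma A/m$ at level $1$ with cost $O(h^2)$, for any fixed $0<\gamma\le1$. Precede this by multiplying $x$ by $m^{1/4}$ and $y$ by $m^{-1/4}$, and undo these scalings afterwards. The result adds $\gamma A/\sqrt m$ at level $m^{1/4}$. Since $d\ge\sqrt m$, the third claim follows.
\end{proof}

\subsection{Feedback}

Put $g=\omega^{\trace B}$, so that $\omega^A=g\Id$. We would like to replace $\omega^A$ by a polynomial of degree $O(d)$, but the large eigenvalues of $A$ would make Lemma~\ref{lem:cheb} inapplicable. We first move them.

Let $P$ and $P'$ be the spectral projections of $A$ for $|\lambda|>d$ and for $|\lambda|>4d$, respectively. There is a constant $K_0\times K$ matrix $R$ with orthonormal rows such that, for every $B$,
$$ \|Rx\|\ge\frac{\|x\|}{2m}\qquad\mbox{for all $x$ in the range of $P$.} $$
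Indeed, $\rank P\le\mu K=o(K_0)$. The Johnson-Lindenstrauss concentration bound \cite[Section 5.3]{Ver} and a net argument show that a random $R$ fails for a given $P$ with probability $e^{-\Omega(K_0)}$, and there are at most $3^m$ projections $P$. Using the pseudo-inverse, put $W=R^*((RP)^+)^*$. Then
\begin{equation}\label{eq:W}
PW=P\ ,\qquad\|W\|\le2m\ ,\qquad\rank W\le\mu K\ .
\end{equation}
If $E$ depends only on $\diag B$ and has norm $m^{O(1)}$, then $WEW^*$ is tame and has the form $R^*\Theta R$. After a constant unitary change of basis, adding it is a single look-up on $2K_0$ coordinates. This has level $1$ and cost $O(1/m)$.

Let $\psi(\lambda)=U_{j_0}(\lambda/2d)$, where $j_0=O(\log m)$ is chosen below. Let $Z$ be the inverse of $\psi(A)$ on the range of $P'$, extended by zero, so that $\|Z\|\le3^{-j_0}$. Define $Y=\psi(A)WZ$ and the Hermitian matrices
$$ A_0=A-P'(A-4d\Id)P'\ ,\qquad A_1=A-Y(A-4d\Id)Y^*\ . $$
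Thus $A_0$ is $A$ with all eigenvalues outside $[-4d,4d]$ moved to $4d$. The matrix $A_1$ is the substitute for $A_0$ that we can afford.

The matrices $U_j(A/2d)$ with $j\le j_0+1$ have norm $m^{O(\log m)}$, and norm at most $2$ on the kernel of $P$. They are therefore tame, and Lemma~\ref{lem:cheb} lets us add $\psi(A)$. Moreover $A_1=A-\psi(A)WEW^*\psi(A)$ with $E=Z(A-4d\Id)Z$. By Lemma~\ref{lem:shear},
\begin{equation}\label{eq:A1cost}
\mbox{$A_1/(10d)$ can be added at level $m^{1/4}$ with cost $O(h^2\log m)$.}
\end{equation}

To compare $A_1$ with $A_0$, let $P_\lambda$ be the spectral projections of $A_0$, for the integers $|\lambda|\le4d$. Define
$$ \K:(\C^K)^{8d+1}\to\C^K\ ,\qquad \K(x_\lambda)_\lambda=\sum_\lambda P_\lambda Wx_\lambda\ . $$
Then $\|\K\|\le2m$. By \eqref{eq:W}, $P_\lambda W=P_\lambda$ for $|\lambda|>d$, and $PY=P'$. Let $\iota x$ have component $P'x$ at $\lambda=4d$ and all other components zero. Let $\eta x$ have components $\psi(\lambda)Zx$ for $|\lambda|\le d$ and all other components zero. Then
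$$ P'=\K\iota\ ,\qquad Y=\K(\iota+\eta)\ ,\qquad\|\iota\|\le1\ ,\qquad\|\eta\|\le2\sqrt{2d+1}\cdot3^{-j_0}\ . $$
Consequently
\begin{equation}\label{eq:Delta}
A_1-A_0=\K\Delta\K^*\ ,\qquad\|\Delta\|\le m^{O(1)}3^{-j_0}\ .
\end{equation}
We choose $j_0=O(\log m)$ so that $\|\Delta\|\le m^{-C_2}$, where the absolute constant $C_2$ is large enough to absorb the polynomial factors below. In particular, $\|A_1\|\le5d$.

\subsection{Exact Correction}

A polynomial in $A_1$ will only approximate $g\Id$. We show that its error can be subtracted exactly, at a comparable cost. Put $J=100d$ and $u_j(\lambda)=U_j(\lambda/10d)$.

\begin{lem}\label{lem:interp}
Given values $v_\lambda$ of modulus at most $1$ for the integers $|\lambda|\le5d$, there is a polynomial $\sum_{j<J}a_ju_j$ taking these values, with $a_j=O(1)$. All partial sums of $\sum_ja_ju_j$ and of $\sum_ja_ju_{j-1}$ are $O(\log d)$ on $[-5d,5d]$.
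\end{lem}
\begin{proof}
Let $\theta_\lambda=\arccos(\lambda/10d)\in[\pi/3,2\pi/3]$. The nodes $\pm\theta_\lambda$ are at distance at least $10/J$ from each other. The kernel $\big(\sin(J\theta/2)/(J\sin(\theta/2))\big)^2$ has degree $J-1$, equals $1$ at $0$, and is at most $\min(1,\pi^2/(J\theta)^2)$ for $|\theta|\le\pi$. When it is centered at one node, its sum over the other nodes is at most $2\sum_{l\ge1}\pi^2/(10l)^2<1/3$. By diagonal dominance, a combination $f$ of these translates, with coefficients of modulus at most $3/2$, satisfies $f(\pm\theta_\lambda)=\pm v_\lambda\sin\theta_\lambda$. The same estimate gives $\|f\|_\infty=O(1)$.

Write the odd part of $f$ as $\sum_{j<J}a_j\sin((j+1)\theta)$. Then $a_j=O(1)$, and $\sum_ja_ju_j$ takes the required values. The partial sums of $\sum_ja_je^{\pm i(j+1)\theta}$ are, up to a constant factor, convolutions of this odd part with modulated Dirichlet kernels. Hence they are $O(\log J)$. The claim follows because $\sin\theta\ge1/2$ on $[\pi/3,2\pi/3]$.
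\end{proof}

Let $p$ be the polynomial given by the lemma for the values $\omega^\lambda$. For $|\lambda|\le4d$, let $\phi_\lambda$ be the one that is $1$ at $\lambda$ and $0$ at the other nodes.

\begin{lem}\label{lem:exact}
There are matrices $E_{jl}$ of norm $m^{O(1)}$, depending only on $\diag B$, such that
$$ g\Id=p(A_1)-\sum_{j,l<J}u_j(A_1)\,WE_{jl}W^*\,u_l(A_1)\ . $$
\end{lem}
\begin{proof}
Let $\hat A_0$ act on $(\C^K)^{8d+1}$ by multiplying component $\lambda$ by $\lambda$, and put $\hat A_1=\hat A_0+\Delta\K^*\K$. By \eqref{eq:Delta},
\begin{equation}\label{eq:lift}
A_0\K=\K\hat A_0\ ,\qquad A_1\K=\K\hat A_1\ .
\end{equation}
The generating function $(1-2zx+z^2)^{-1}$ of the $U_j$ gives, for any square matrices $X_0,X_1$ of the same order,
\begin{equation}\label{eq:duhamel}
u_j(X_1)-u_j(X_0)=\frac1{5d}\sum_{l<j}u_l(X_1)(X_1-X_0)u_{j-1-l}(X_0)\ .
\end{equation}
We have $\|u_j(\hat A_0)\|\le2$ and $\|\hat A_1-\hat A_0\|\le4m^2\|\Delta\|$. Induction on $j\le J$ using \eqref{eq:duhamel} gives $\|u_j(\hat A_1)\|\le3$ and $\|u_j(\hat A_1)-u_j(\hat A_0)\|=O(m^2\|\Delta\|)$.

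Now apply \eqref{eq:duhamel} to $A_0,A_1$, and use \eqref{eq:Delta} and \eqref{eq:lift}. This shows that $p(A_1)-p(A_0)=\K E'\K^*$ with $\|E'\|\le m^{O(1)}$. By the first claim of Lemma~\ref{lem:A},
$$ p(A_0)-g\Id=(\omega^{4d}-g)P'=(\omega^{4d}-g)\,\K\iota\iota^*\K^*\ . $$
Hence $p(A_1)-g\Id=\K E\K^*$ for some $E$ of norm $m^{O(1)}$.

It remains to express $\K$ through $A_1$. Let $\mathbf1x$ have all components equal to $x$, so that $W=\K\mathbf1$. By \eqref{eq:lift}, the block row $\K_1=(\phi_\lambda(A_1)W)_\lambda$ equals $\K S$, where $S$ is the block row $(\phi_\lambda(\hat A_1)\mathbf1)_\lambda$. Replacing $\hat A_1$ by $\hat A_0$ in $S$ gives the identity matrix. Therefore $\|S-\Id\|\le m^{O(1)}\|\Delta\|\le1/2$, and
$$ p(A_1)-g\Id=\K_1S^{-1}E(S^{-1})^*\K_1^*\ . $$
Expanding each $\phi_\lambda$ in the polynomials $u_j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
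Write $WE_{jl}W^*=R^*\Theta_{jl}R$ with $\Theta_{jl}=RWE_{jl}W^*R^*$. The block matrix $\Theta=(\Theta_{jl})$ has order $JK_0\le K$, rank at most $J\mu K$ and norm $m^{O(1)}$. Pad it with zeros to order $K$. Then $J^2\Theta$ is tame, and it can be added by one look-up of cost $O(J/m)$. Let $Z_l$ apply $R$ and place the result in the $l$'th block of $K_0$ coordinates, and put $\Phi=J^{-1}\sum_{l<J}Z_lu_l(A_1)$. Lemma~\ref{lem:exact} says that
$$ g\Id=p(A_1)-\Phi^*(J^2\Theta)\Phi\ . $$

Since $\|A_1\|\le5d$, all $u_j(A_1)$ have norm at most $2$. Together with Lemma~\ref{lem:interp}, this verifies the hypotheses of Lemma~\ref{lem:cheb} for both $p(A_1)$ and $\Phi$. By \eqref{eq:A1cost} and Lemma~\ref{lem:shear}, we can add $g\Id$ and $\bar g\Id$ at level $m^{1/4}$ with cost $O(Jh^2\log m)=\tilde O(\sqrt m)$.

The three shears $y\leftarrow y+gx$, $x\leftarrow x-\bar gy$, $y\leftarrow y+gx$ take $(x,y)$ to $(-\bar gy,gx)$. After a signed swap, this multiplies one register by $g$ and another by $\bar g$. As $\bar g^2=g$, we have $\diag(g,\bar g,1)\diag(1,\bar g,g)=\diag(g,g,g)$. Four such operations therefore multiply all six registers by $g$. The resulting extended scheme is correct. It has cost $\tilde O(\sqrt m)$ and level $m^{1/4}$, and hence mean stretch $\tilde O(m^{1/4})$.
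\end{proof}

\section{From Schemes to Circuits}\label{sec:circuits}

Fix $0<\eps<1/2$; implied constants may now depend on $\eps$. Put $\tau(k)=k\kappa^{-1+\eps}+k^{1/2+\eps}$. A monomial unitary matrix takes $O(1)$ unitary gates per coordinate. Concatenating circuits that each compute a unitary matrix does not increase the stretch.

\subsection{Kronecker Products}

Let $G$ be the circulant matrix on $\Fthree$ that multiplies the character of frequency $\xi$ by $\omega^{\xi^2}$. It is unitary, has no zero entries, and satisfies $G^3=\Id$.

\begin{lem}\label{lem:G}
For $k\ge1$ and $M\ge2^k$, the matrix $G^{\otimes k}\otimes\Id_M$ has a circuit of stretch at most $\sqrt\kappa$ with $O(\tau(k))$ gates per coordinate.
\end{lem}
\begin{proof}
Take the scheme of Theorem~\ref{thm:scheme} for $\delta=\eps/6$, with order $m$ and width $w$. Put $c=m^{1/2+\delta}\ge2$ and $\Lambda=m^{1/4+\delta}$. Fix a decomposition of each constant step into gates, and let $C_0\geq1$ bound the stretch of these decompositions.

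We claim that if $m^\ell\le k$ and $w^\ell$ divides $M$, there is a circuit of stretch at most $C_0\Lambda^\ell$ with $\tau_\ell(k)$ gates per coordinate, where
$$ \tau_0(k)=O(k)\ ,\qquad\tau_\ell(k)\le c\,\tau_{\ell-1}(\lfloor k/m\rfloor)+O(1)\ . $$
(The claim does not assume $M\ge2^k$.) For $\ell=0$, apply the $k$ factors one at a time by unitary gates.

For $\ell\ge1$, put $f=\lfloor k/m\rfloor$ and apply $k-mf$ of the factors in the same way. A frequency of the remaining $\Fthree^{mf}$ is a tuple $\xi_1,\dots,\xi_m\in\Fthree^f$. Put $B_{ij}=\langle\xi_i,\xi_j\rangle$. Then $G^{\otimes mf}$ multiplies this frequency by $\omega^{\trace B}$. Group the copies into sets of $w$, and run the scheme on each set, at all frequencies simultaneously. No change to the frequency basis is needed, as we now check.

A constant step acts only on the index of the copy, and takes $O(1)$ gates per coordinate. A query $u\ne0$ multiplies each frequency by $\omega^{\langle\zeta,\zeta\rangle}$, where $\zeta=\sum_iu_i\xi_i$. An invertible linear change of variables in $\Fthree^{mf}$, which is a permutation of the coordinates, makes $\zeta$ the first block of the frequency. The query is then $G^{\otimes f}\otimes\Id$, with a multiplicity divisible by $w^{\ell-1}$, and we implement it recursively. This gives the recurrence. Between steps, the partial product is unitarily equivalent to a direct sum of matrices $M_t(B)$, up to a unitary factor. So the stretch is at most $\Lambda\cdot C_0\Lambda^{\ell-1}$, which proves the claim.

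The recurrence gives $\tau_\ell(k)=O(k(c/m)^\ell+c^\ell)=O(k(m^\ell)^{-1/2+\delta})$. Choose the largest $\ell\ge1$ with $m^\ell\le k$ and $C_0\Lambda^\ell\le\sqrt\kappa$. If there is none, use the unitary circuit with $\ell=0$. Then either $m^\ell=\Omega(k)$ or $m^\ell=\Omega(\kappa^{2/(1+4\delta)})$. Since $(1-2\delta)/(1+4\delta)\ge1-\eps$, in both cases $\tau_\ell(k)=O(\tau(k))$. For general $M\ge2^k$, fewer than $w^\ell=k^{O(1)}$ copies are left over. Treating them by the unitary circuit adds $O(1)$ gates per coordinate.
\end{proof}

Call a unitary matrix a \emph{stage} if it consists of unitary gates on disjoint coordinates and a permutation.

\begin{lem}\label{lem:kron}
Suppose each of $V_1,\dots,V_r$ has order divisible by $6$ and is a product of at most $s$ stages. Then $V_1\otimes\dots\otimes V_r$ has a circuit of stretch at most $\sqrt\kappa$ with $O(s\tau(r))$ gates per coordinate.
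\end{lem}
\begin{proof}
The diagonal unitary matrices and their conjugates by $G$ generate a connected Lie subgroup of $U(3)$. Its complexified Lie algebra contains the diagonal matrices and a matrix with no zero entries, and therefore contains all matrix units. So the subgroup is $U(3)$. It follows that $G\otimes\Id_2$ and the monomial unitary matrices generate $U(6)$. In particular, $H\otimes\Id_3$ is a fixed finite word in them.

Every $2\times2$ unitary matrix has the form $D_1HD_2HD_3$ with diagonal unitary $D_i$. Hence, padding with identity stages, all the $V_i$ are alternating products of monomial unitary matrices and matrices $G\otimes\Id$, of one common length $O(s)$. Take the Kronecker product position by position. Each resulting factor is either monomial or, up to permutations, $G^{\otimes r}\otimes\Id_M$ with $M\ge2^r$. Now use Lemma~\ref{lem:G}.
\end{proof}

\subsection{The Fourier Transform}

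To change the order of a Fourier transform without losing unitarity, we combine Bluestein's identity \cite{Blu} with oblivious amplitude amplification \cite{BCCKS}. Amplitude amplification was used for exact quantum Fourier transforms in \cite{MZ}.

\begin{lem}\label{lem:embed}
Let $3p\le p'<6p$. Some unitary matrix $F_p\oplus V'$ of order $2p'$ is a product of $O(1)$ stages and $O(1)$ copies of $F_{p'}\oplus\Id$. The same holds for the matrix $F_p\otimes\Id_{18}$.
\end{lem}
\begin{proof}
Up to diagonal unitary factors, $F_p$ is the Toeplitz matrix $T(j,l)=t_{j-l}$, where $t_j=p^{-1/2}e^{\pi ij^2/p}$. Since $t_{j+p}=(-1)^pt_j$, we can write $t_j=p^{-1}\sum_l\lambda_le^{ij\theta_l}$ with $p$ equally spaced angles $\theta_l$. The $\lambda_l$ are the eigenvalues of $T$, so $|\lambda_l|=1$.

Let $f_N\ge0$ be the Fej\'er kernel, with coefficients $(1-|j|/N)_+$. The coefficients $v_j$ of $2f_{2p}-f_p$ equal $1$ for $|j|\le p$ and $0$ for $|j|\ge2p$. The average of $f_p$ over $p$ equally spaced points is $1$, and that of $f_{2p}$ is at most $2$. Therefore
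$$ \Big|\sum_jv_jt_je^{-ij\theta}\Big|=\Big|\frac1p\sum_l\lambda_l(2f_{2p}-f_p)(\theta_l-\theta)\Big|\le5\ . $$
Periodizing $v_jt_j$ modulo $p'$ thus gives a circulant matrix of norm at most $5$ whose upper left corner is $T$. Multiply it by $\sin(\pi/18)<1/5$, diagonalize it by $F_{p'}$, and complete each eigenvalue to a $2\times2$ unitary matrix. This gives a unitary matrix $U$ of order $2p'$ with corner $\sin(\pi/18)\,T$. Both $U$ and $U^{-1}$ are products of the allowed kind, because $F_{p'}^{-1}$ is $F_{p'}$ times a permutation.

Let $S=\Id_p\oplus(-\Id)$, and let $x$ be supported on the first $p$ coordinates. The matrix $-USU^{-1}S$ acts on the plane spanned by $Ux$ and $Tx$ as a rotation by $\pi/9$ that moves $Ux$ toward $Tx$. The angle between these two vectors is $4\pi/9$, so $(-USU^{-1}S)^4Ux=Tx$. Restoring the diagonal factors gives a unitary matrix $V=F_p\oplus V'$.

For the second claim, take two of the $18$ copies, $x$ and $y$, and borrow $2p'-p$ coordinates $v$ from the others. Apply $V$ to $(x,v)$, swap $x$ and $y$, and apply $V^{-1}$. This takes $(x,v,y)$ to $(F_p^{-1}y,v,F_px)$. Up to permutations, it applies $F_p$ to both copies and restores $v$. Repeat for nine pairs.
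\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large. Let first $n=2^k$. Up to permutations, $H_n$ is a product of $O(1)$ matrices $H^{\otimes r}\otimes\Id$ with $r\le k/4$. Group the copies of $H^{\otimes r}$ into batches of $3^r$. A batch is $(H\otimes\Id_3)^{\otimes r}$ up to permutations, and Lemma~\ref{lem:kron} applies to it. The leftover copies take at most $3^rr2^r\le n$ unitary gates. This proves the claim for $H_n$.

For $F_n$, start with an arbitrary large integer $p$. Let $p_1,\dots,p_r$ be the first $r$ odd primes, with $r$ maximal subject to $p_1\cdots p_r\le3p$. Choose $a\geq0$ with $3p\le p'=2^ap_1\cdots p_r<6p$. By Chebyshev's estimates, both $a$ and $\log p_r$ are $O(\log\log p)$, and $r=O(\log p/\log\log p)$.

Apply Lemma~\ref{lem:embed} to each $p_i$, taking a power of two as the larger order and using the FFT for it. This shows that $F_{p_i}\otimes\Id_{18}$ is a product of $O(\log\log p)$ stages. Up to permutations, $F_{p'}$ is $F_{2^a}\otimes F_{p_1}\otimes\dots\otimes F_{p_r}$ \cite{Good}. Use the FFT for the first factor and Lemma~\ref{lem:kron} for the others. We obtain a circuit for $F_{p'}\otimes\Id_{18^r}$ of stretch at most $\sqrt\kappa$, with
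\begin{equation}\label{eq:final}
O(\tau(r)\log\log p)=O\big(\kappa^{-1+\eps}\log p+(\log p)^{1/2+\eps}\log\log p\big)
\end{equation}
gates per coordinate. By Lemma~\ref{lem:embed}, the same bounds hold for $F_p\otimes\Id_{18^{r+1}}$. Note that $18^{r+1}=p^{o(1)}$.

Write $n=n_1n_2$ with powers of two $n_1\le n_2\le2n_1$. The Cooley-Tukey identity expresses $F_n$ as a product of $F_{n_1}\otimes\Id_{n_2}$, $F_{n_2}\otimes\Id_{n_1}$ and monomial unitary matrices. For each of $p=n_1$ and $p=n_2$, group the copies of $F_p$ into batches of $18^{r+1}$ and use \eqref{eq:final}. The leftover copies take $n^{1/2+o(1)}$ gates by the FFT. Running the argument with $\eps/2$ absorbs the factor $\log\log p$.

Finally, for arbitrary $n$, apply the first claim of Lemma~\ref{lem:embed} with $p=n$ and with $p'$ a power of two. The circuit has $2p'<12n$ coordinates, and uses $O(1)$ times the circuit just constructed for $F_{p'}$.
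\end{proof}

\begin{thebibliography}{99}

\bibitem{A13} N. Ailon. A lower bound for Fourier transform computation in a linear model over 2x2 unitary gates using matrix entropy. \emph{Chicago J. Theor. Comput. Sci.}, 2013. arXiv:1305.4745.

\bibitem{A15} N. Ailon. Tighter Fourier transform lower bounds. In \emph{ICALP}, 2015. arXiv:1404.1741.

\bibitem{A16} N. Ailon. An $\Omega((n\log n)/R)$ lower bound for Fourier transform computation in the $R$-well conditioned model. \emph{ACM Trans. Comput. Theory}, 8(1), 2016. arXiv:1403.1307.

\bibitem{Apara} N. Ailon. Paraunitary matrices, entropy, algebraic condition number and Fourier computation. arXiv:1609.03278.

\bibitem{AY} N. Ailon and G. Yehuda. The complexity of computing (almost) orthogonal matrices with $\eps$-copies of the Fourier transform. arXiv:1604.02557.

\bibitem{AW} J. Alman and R. Williams. Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.

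\bibitem{BC} M. Ben-Or and R. Cleve. Computing algebraic formulas using a constant number of registers. \emph{SIAM J. Comput.}, 21(1), 1992.

\bibitem{BCCKS} D. Berry, A. Childs, R. Cleve, R. Kothari and R. Somma. Exponential improvement in precision for simulating sparse Hamiltonians. In \emph{STOC}, 2014.

\bibitem{Blu} L. Bluestein. A linear filtering approach to the computation of discrete Fourier transform. \emph{IEEE Trans. Audio Electroacoust.}, 18(4), 1970.

\bibitem{BCKLS} H. Buhrman, R. Cleve, M. Kouck\'y, B. Loff and F. Speelman. Computing with a full memory: catalytic space. In \emph{STOC}, 2014.

\bibitem{CT} J. Cooley and J. Tukey. An algorithm for the machine calculation of complex Fourier series. \emph{Math. Comp.}, 19, 1965.

\bibitem{FW} P. Frankl and R. Wilson. Intersection theorems with geometric consequences. \emph{Combinatorica}, 1(4), 1981.

\bibitem{Good} I. J. Good. The interaction algorithm and practical Fourier analysis. \emph{J. Roy. Statist. Soc. B}, 20(2), 1958.

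\bibitem{MP} M. Marcus and G. Pisier. \emph{Random Fourier Series with Applications to Harmonic Analysis}. Princeton University Press, 1981.

\bibitem{Mec} E. Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.

\bibitem{Mor} J. Morgenstern. Note on a lower bound on the linear complexity of the fast Fourier transform. \emph{J. ACM}, 20(2), 1973.

\bibitem{MZ} M. Mosca and C. Zalka. Exact quantum Fourier transforms and discrete logarithm algorithms. \emph{Int. J. Quantum Inf.}, 2(1), 2004.

\bibitem{O1} OpenAI. Finite tensor savings and exact Fourier circuits. Preprint, September 2026.

\bibitem{O2} OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, September 2026.

\bibitem{O3} OpenAI. The logarithmic exponent of finite Fourier transforms. Preprint, 2026.

\bibitem{Tom} T. S. Tomar. Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth. arXiv:2612.00720, 2026.

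\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{YL} Z. Yao and S. Liu. A numerical refinement of an exact discrete Fourier transform bound. arXiv:2611.01257, 2026.

\end{thebibliography}
\end{document}
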